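\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\jj}{{\mathbf j}}
\newcommand{\sqf}{\operatorname{sqf}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\del}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Squarefree parts and discriminants]{Squarefree parts of polynomial values and discriminants of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11D45; Secondary 11C08, 11G05, 11J68}

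\begin{abstract}
Given a squarefree $f \in \Z[x]$ of degree $d \ge 3$, we prove that only
$O(D^{1-\delta})$ integers in $[-D,D]$ occur as the squarefree part of a value
of $f$, for some $\delta>0$.
For irreducible $f$ we obtain the exponent $1/2+2/\sqrt d$.
Given an elliptic curve over $\Q$, we prove that only $O(X^{29/30+\epsilon})$
of its quadratic twists up to $X$ have a nontrivial integral point.
Finally, we prove that there are $O(X^{31/32+\epsilon})$ elliptic curves over
$\Q$ with minimal discriminant of absolute value at most $X$.
All the results are unconditional, and none restricts the height of the
solutions.
\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

A nonzero integer can be written as $ay^2$ for exactly one squarefree integer
$a$, its {\em squarefree part}.
Let $f \in \Z[x]$ have degree $d \ge 3$ and no repeated roots.
How many integers $a$ with $|a| \le D$ are squarefree parts of values of $f$?
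The arguments $x=O(D^{1/d})$ should supply about $D^{1/d}$ of them.
A random integer of size $|x|^d$ has squarefree part at most $D$ with
probability about $D^{1/2}|x|^{-d/2}$, so all the larger arguments together
should supply no more than that.
Granville~\cite{granville2007} conjectured an asymptotic formula of order
$D^{1/d}$, and showed that the $abc$ conjecture gives the upper bound
$D^{1/(d-2)+o(1)}$.

The role of the $abc$ conjecture is to forbid a polynomial value from having a
very large square factor.
It plays the same role in the theorems of Granville~\cite{granville1998} and
Poonen~\cite{poonen2003} on the density of squarefree values, and in Poonen's
estimate for the image of $\{f(1),\dots,f(B)\}$ in $\Q^*/\Q^{*2}$.
Our question is about the image of all of $f(\Z)$.
Without $abc$, the known bounds for the solutions of $ay^2=f(x)$ allow $x$ to
be exponentially large in $a$.
Thus one must exclude the possibility that most of these equations have one
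enormous solution each.

Sieves, character sums and Selmer groups give some information.
Chan~\cite{chan2021} proved that almost all congruent number curves have no
nontrivial integral point.
Browning and Chan~\cite{browningchan} extended this to the quadratic twists of
any elliptic curve, saving a power of a logarithm, subject in one case to a weak
Hall--Lang conjecture.
Choi~\cite{choi} showed that Goldfeld's conjecture forces the moments of the
number of such points to tend to zero.
See~\cite{newpoints} for density zero results on hyperelliptic twists.
As far as we know, no unconditional power saving has been proved in any of these
problems.

The same obstacle appears for the two-variable polynomial $4a^3+27b^2$.
Poonen~\cite[\S3]{poonen2003} applied his sieve to count elliptic curves with
squarefree discriminant over ${\mathbf F}_q[t]$, ordered by the degree of the
discriminant.
Over $\Z$, a small discriminant may come from huge $a$ and $b$.
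Brumer and McGuinness~\cite{brumermcguinness} conjectured that the number of
elliptic curves over $\Q$ with minimal discriminant at most $X$ in absolute
value is asymptotic to a constant times $X^{5/6}$.
Chan and Koymans~\cite{chankoymans} recently deduced this from the $abc$
conjecture, and proved it unconditionally for the curves with
$c_4 \le X^{8/3-\delta}$.
For all curves, the best unconditional bound that we know of is $O(X)$.
It follows from Mordell's correspondence with binary cubic
forms~\cite{mordell1969}, Davenport's count of those forms~\cite{davenport1951},
and a uniform bound for the number of solutions of a Thue equation.
(Duke and Kowalski~\cite{dukekowalski} obtain $O(X^{1+\epsilon})$ for the larger
set of curves of conductor at most $X$.)

In this paper we save a power in all of these problems.
After a descent, each problem concerns a family of affine curves with at least
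three points at infinity.
We compare integral points that lie on {\em different} curves of the family,
with nearby parameters.
An auxiliary polynomial shows that they satisfy an extra equation.
If the points are not too large, Hilbert's irreducibility theorem shows that
there are few of them.
If they are very large, we differentiate along the family and use a Wronskian to
eliminate the points from the equation.
What remains is an equation of bounded degree in the parameters alone.

The ingredients have a long history.
Auxiliary polynomials of very unequal degrees, and the Wronskian, come from
Thue~\cite{thue1909} and Roth~\cite{roth1955}.
The determinant estimate is in the style of Bombieri and
Pila~\cite{bombieripila} and Heath-Brown~\cite{heathbrown2002}.
Counting functions against their expansions at one point at infinity is the idea
of Corvaja and Zannier~\cite{corvajazannier}.
Factoring $x-\theta$ in a number field and confining the factors to small boxes
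is the method of Reuss~\cite{reuss2015} for power-free values, which was
recently extended in~\cite{openai2026} to squarefree values of quartics.
Those two papers count arguments $x$ up to a given bound.

We do not reach the conjectured exponents, and we do not remove the $abc$
conjecture from the density theorems of~\cite{granville1998}
and~\cite{poonen2003}.

\section{Notation}
\label{notation}

Write $\sqf(n)$ for the squarefree part of a nonzero integer $n$.
For $f \in \Z[x]$, define
$$N_f(D):=\#\{\, a \in \Z : |a| \le D \text{ and $a=\sqf(f(x))$ for some
$x \in \Z$ with $f(x) \ne 0$} \,\}.$$
The symbol $\epsilon$ denotes an arbitrarily small positive number.
Implied constants may depend on $\epsilon$, on $f$, and on other data declared
to be fixed.

If $t$ is a complex vector, $|t|$ is the largest absolute value of a coordinate.
If $k$ is a multi-index, $|k|$ is the sum of its entries.
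If $t$ is an algebraic number, or a vector of such, $\|t\|$ is the largest
absolute value of a conjugate of a coordinate.
An algebraic function has {\em complexity at most $C$} if it and its arguments
satisfy a nonzero polynomial equation over $\C$ of total degree at most $C$.

\section{Theorems}
\label{theorems}

\begin{theorem}[Squarefree parts]
\label{parts}
Let $f \in \Z[x]$ have degree $d \ge 3$ and no repeated roots. Then
$$N_f(D) \ll D^{1-7/(32d)+\epsilon}.$$
\end{theorem}

When $f$ is irreducible of large degree, we save almost a square root.

\begin{theorem}[Squarefree parts in large degree]
\label{largedegree}
Let $f \in \Z[x]$ be irreducible of degree $d \ge 3$. Then
$$N_f(D) \ll D^{1/2+2/\sqrt d}.$$
\end{theorem}

The Weierstrass model of a quadratic twist has more integral points than the
model $Dy^2=f(x)$.
The next theorem concerns this larger set, for which the expected count has
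order $X^{1/2}$~\cite{browningchan}.

\begin{theorem}[Twists of an elliptic curve]
\label{twists}
Let $x^3+a_2x^2+a_4x+a_6 \in \Z[x]$ have no repeated roots.
The number of squarefree $D$ with $|D| \le X$ for which
$$y^2=x^3+a_2Dx^2+a_4D^2x+a_6D^3$$
has an integer solution with $y \ne 0$ is $O(X^{29/30+\epsilon})$.
\end{theorem}

\begin{theorem}[Discriminants]
\label{discriminants}
We have
$$\#\{\, (a,b) \in \Z^2 : 0<|4a^3+27b^2| \le X \,\} \ll X^{31/32+\epsilon}.$$
\end{theorem}

\begin{cor}
\label{corollary}
Each of the following is $O(X^{31/32+\epsilon})$:
\begin{enumerate}
\item the number of elliptic curves over $\Q$ whose minimal discriminant
$\Delta$ satisfies $|\Delta| \le X$;
\item the number of integers $k$ with $|k| \le X$ for which $y^2=x^3+k$ has an
integer solution;
\item the number of primes $p \le X$ that are conductors of elliptic curves over
$\Q$.
\end{enumerate}
\end{cor}

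For (1), take $(a,b)=(-27c_4,-54c_6)$, so that $4a^3+27b^2=-2^83^{12}\Delta$.
For (2), take $(a,b)=(-3x,2y)$, so that $4a^3+27b^2=108k$.
Part (3) follows from (1), since a curve of prime conductor $p>37$ has
$\Delta=\pm p$ unless $p-64$ is a square~\cite{mestreoesterle}.

\section{Preliminaries}
\label{preliminaries}

We use the following published results.

\begin{itemize}
\item[(R1)] \cite[Theorem~2.2]{beg2013}
Let $g \in \Z[x]$ have degree $d \ge 3$ and no repeated roots, and let $a$ be a
nonzero integer.
If $a$ and the coefficients of $g$ have absolute value at most $Y$, then every
integer solution of $ay^2=g(x)$ satisfies $|x| \le \exp(O_d(Y^{50d^4}))$.
\item[(R2)] \cite{baker1968,bombierischmidt}
Let $F$ be an irreducible integral binary cubic form with coefficients of
absolute value at most $Y$, where $Y \ge 2$.
Then $F(u,v)=1$ has $O(1)$ integer solutions, and they satisfy
$|u|,|v| \le \exp(Y^{O(1)})$.
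The implied constants are absolute.
\item[(R3)] \cite{waldschmidt1977,skoda1977}
If a nonzero polynomial of degree $A$ vanishes to order at least $k \ge 1$ at
each point of a finite subset of $\C^m$, then some nonzero polynomial of degree
at most $mA/k$ vanishes on that subset.
\item[(R4)] \cite[Theorem~15]{heathbrown2002}
Let $G \in \Z[t,z]$ be absolutely irreducible of bounded degree, and let
$U,Y \ge 2$.
Let $M$ be the largest value of $U^iY^j$ over the monomials $t^iz^j$ occurring
in $G$.
Then $G$ has $O(M^\epsilon \exp(\log U \log Y/\log M))$ integer zeros with
$|t| \le U$ and $|z| \le Y$, uniformly in its coefficients.
\end{itemize}

Let $T \ge 2$.
Call a polynomial over $\Z$ {\em small} if it has degree $O(1)$ and coefficients
of size $T^{O(1)}$.
The irreducible factors of a small polynomial are small.

\begin{lemma}
\label{hilbert}
Let $I$ be an interval of length $U \ge 2$ whose endpoints have size $T^{O(1)}$.
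\begin{enumerate}
\item Let $G \in \Z[t,z]$ be small, irreducible over $\Q$, and of degree at
least $2$ in $z$.
Then $G(t,z)=0$ has a rational solution $z$ for only $O(U^{1/2}T^\epsilon)$
integers $t \in I$.
\item Let $P,Q \in \Z[t]$ be small and relatively prime in $\Q[t]$.
Then $\gcd(P(t),Q(t))$ takes only $O(T^\epsilon)$ values for $t \in \Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After an integer translation, we may assume $|t| \le U$.
Let $e$ and $g(t)$ be the degree and the leading coefficient of $G$ with respect
to $z$.
Then $G^*(t,z):=g^{e-1}G(t,z/g)$ is small, irreducible, and monic in $z$.
Apart from the $O(1)$ zeros of $g$, each $t$ to be counted gives an integer zero
of $G^*$ with $|z| \le Y$, for some $Y=T^{O(1)}$.
If $G^*$ is not absolutely irreducible, it has $O(1)$ rational zeros.
Otherwise (R4) applies with $M \ge Y^2$.

(2) The ideal $(P,Q)$ of $\Z[t]$ contains a nonzero integer of size $T^{O(1)}$,
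and the gcd divides it.
\end{proof}

\section{Auxiliary polynomials}
\label{auxiliary}

In this section we fix a number field $L \subset \C$, an integer $m \ge 1$, and
real numbers $0<\kappa<1$ and $n>0$ such that
\begin{equation}
\label{threshold}
\kappa^m n > \left( \frac{m+2}{m+1} \right)^{m+1}.
\end{equation}
In the applications, $m$ is the number of parameters, and $n$ is slightly less
than the number of points at infinity on a fiber.
For $m=1$ the condition is $\kappa n>9/4$, so three points at infinity are
enough.

Let $r \ge 1$ be an integer, let $C \ge 2$, let $T$ be large, and let
$\tau \ge \frac13 \log T$.
A {\em cluster} is a finite family of pairs $(t_\nu,\phi_\nu)$, with
$t_\nu \in \OO_L^m$ and $\phi_\nu \in L[[s_1,\dots,s_m]]^r$, that satisfies the
following three conditions.

\begin{itemize}
\item[(C1)] For each $\nu$ there is a nonzero $q_\nu \in \OO_L$ with
$\|q_\nu\| \le T^C$ such that $\phi_\nu(q_\nu s)$ has coefficients in $\OO_L$.
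\item[(C2)] For each embedding $\sigma: L \to \C$, there are a point
$t^\sigma \in \C^m$ with $|t^\sigma| \le CT$, numbers
$\mu_1,\dots,\mu_r \in [T^{-C},T^C]$, and a holomorphic map
$\Gamma=(\Gamma_1,\dots,\Gamma_r)$ on the polydisc
$$|t-t^\sigma| \le T/C, \qquad |w| \le 1/C$$
in $\C^m \times \C$, with $|\Gamma_j| \le \mu_j$, having the following property.
For each $\nu$ there are $\lambda_\nu \in \C^*$ and $w_\nu \in \C$ such that
\begin{gather*}
\sigma\phi_\nu(s)=\lambda_\nu \, \Gamma(\sigma t_\nu+s,w_\nu), \qquad
|\sigma t_\nu-t^\sigma| \le CT^{1-\kappa}, \\
|w_\nu| \le Ce^{-\tau}, \qquad
|\lambda_\nu| (\mu_1\cdots\mu_r)^{1/r} \le Ce^{r\tau/n}.
\end{gather*}
\item[(C3)] When $\sigma$ is the inclusion, $\Gamma(t,w)=\Lambda(t)\psi(w)$,
where $\Lambda$ is an invertible $r \times r$ matrix and $\psi$ is a column
vector with linearly independent entries.
The entries of both are holomorphic algebraic functions of complexity at most
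$C$.
\end{itemize}

One should think of $\phi_\nu(0)$ as a list of monomials in the coordinates of
an integral point on the fiber over $t_\nu$.
The series $\phi_\nu(s)$ carries this point to the neighboring fibers, and
$w_\nu$ is a local coordinate at infinity.
We impose no upper bound on $\tau$.

\begin{lemma}
\label{mainlemma}
Suppose that $r$ is sufficiently large in terms of $m,\kappa,n$.
Fix $r$ and $C$, and let $T$ be sufficiently large.
Then for each cluster at least one of the following holds.
\begin{itemize}
\item[(a)] There is a nonzero row vector $P \in \OO_L[t]^r$ of degree $O(1)$,
whose coefficients have $\|\cdot\| \le T^{O(1)}$, such that
$P(t_\nu)\phi_\nu(0)=0$ for all $\nu$.
\item[(b)] There are a nonzero $R \in \C[t]$ of degree $O(1)$ and a set $\Omega$
of $O(1)$ complex numbers such that, for each $\nu$, either $R(t_\nu)=0$ or
$w_\nu \in \Omega$.
Here $w_\nu$ is the number attached to the inclusion.
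\end{itemize}
The implied constants do not depend on $T$, on $\tau$, or on the cluster.
\end{lemma}

\begin{proof}
Put
$$h:=\log T, \qquad H:=r\tau/n, \qquad A:=\lfloor (m+1)H/h \rfloor, \qquad
S:=r\binom{A+m}{m}.$$
Since $\tau \ge h/3$, both $h$ and $\tau$ are $O_{m,n}(Ah/r)$.
Let $\eta>0$ be a small constant, to be chosen later.

Form a matrix whose $S$ columns are indexed by the pairs $(u,j)$ with
$u \in \Z_{\ge 0}^m$, $|u| \le A$ and $1 \le j \le r$.
Its rows are indexed by the pairs $(\nu,k)$ with $k \in \Z_{\ge 0}^m$ and
$|k| \le \eta A$.
The entry is $q_\nu^{|k|}$ times the coefficient of $s^k$ in
$(t_\nu+s)^u \phi_{\nu,j}(s)$.
By (C1), the entries lie in $\OO_L$.
We claim that every $S \times S$ minor $\Delta$ is zero.
It suffices to show that $|\sigma\Delta|<1$ for every $\sigma$.

Fix $\sigma$, and rescale by $z:=C(t-t^\sigma)/T$ and $\omega:=Cw$.
Expand $t^u\Gamma_j(t,w)$ in the monomials $z^p\omega^l$.
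By Cauchy's inequality, its coefficients have absolute value at most
$(2CT)^{|u|}\mu_j$.
Row $(\nu,k)$ is obtained by applying to these functions a linear functional,
which takes $z^p\omega^l$ to
$$\lambda_\nu \, (\sigma q_\nu)^{|k|} (C/T)^{|k|} \binom pk
z_\nu^{p-k}\omega_\nu^l.$$
Here $|z_\nu| \le C^2T^{-\kappa}$ and $|\omega_\nu| \le C^2e^{-\tau}$.
Define the weight $\varpi(p,l):=\kappa h|p|+\tau l$.
For large $T$, the displayed number has absolute value at most
$$|\lambda_\nu| \, T^{C\eta A} (2C^2T^{-\kappa})^{|p|}(C^2e^{-\tau})^l
\le |\lambda_\nu| \, T^{C\eta A} e^{-(1-\eta)\varpi(p,l)}.$$
The average of $|u|$ over the columns is $mA/(m+1)$.
Hence the Cauchy--Binet formula and (C2) give
\begin{equation}
\label{cauchybinet}
|\sigma\Delta| \le (S!)^2
\left( (2CT)^{mA/(m+1)} \, Ce^H \, T^{C\eta A} \right)^S
\sum_{\calP} e^{-(1-\eta)\varpi(\calP)},
\end{equation}
where $\calP$ runs through the sets of $S$ distinct indices $(p,l)$, and
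$\varpi(\calP)$ is the sum of their weights.
If $\varpi_0$ is the least value of $\varpi(\calP)$, the last sum is at most
$$e^{-(1-2\eta)\varpi_0} \prod_{p,l} \left( 1+e^{-\eta\varpi(p,l)} \right)
\ll e^{-(1-2\eta)\varpi_0}.$$

To bound $\varpi_0$, attach a unit cube in $\R_{\ge 0}^{m+1}$ to each point of
$\calP$.
The integral of the linear function $\varpi$ over these cubes is at least its
integral over the simplex $\{\varpi \le M\}$ of volume $S$.
Thus
$$\frac{\varpi_0}{S} \ge \frac{m+1}{m+2} M-\frac{m\kappa h+\tau}{2},$$
where
$$M^{m+1}=(m+1)!\,(\kappa h)^m\tau S
\ge \kappa^m n (Ah)^m (m+1)H \ge \kappa^m n (Ah)^{m+1}.$$
By~(\ref{threshold}), the number
$\gamma:=\frac{m+1}{m+2}(\kappa^mn)^{1/(m+1)}$ exceeds $1$.
Since $H \le (A+1)h/(m+1)$ and $\log S=O(A)$, we deduce
from~(\ref{cauchybinet}) that
$$\frac{\log|\sigma\Delta|}{SAh} \le
1+C\eta-(1-2\eta)\gamma+O_{m,n}(1/r)+O(1/h).$$
This is negative if we first choose $r$ large, then $\eta$ small, and then $T$
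large.
The claim follows.

A nonzero vector in the kernel of the matrix is a nonzero $P \in L[t]^r$ of
degree at most $A$ such that
\begin{equation}
\label{highorder}
\text{$P(t_\nu+s)\phi_\nu(s)$ vanishes to order greater than $\eta A$ at $s=0$,
for every $\nu$.}
\end{equation}

\medskip
\noindent{\em Case 1.} $A \le 2r/\eta$.

Then $H=O(h)$, so the entries of the matrix have $\|\cdot\| \le T^{O(1)}$.
Since $S=O(1)$, Cramer's rule gives a $P$ as in (a).

\medskip
\noindent{\em Case 2.} $A>2r/\eta$.

Take $\sigma$ to be the inclusion, and let $(F_1,\dots,F_r):=P(t)\Lambda(t)$.
This vector is nonzero.
Renumber so that $F_1,\dots,F_{r'}$ is a basis of the $\C$-span of its entries.
Then
$$P(t)\Gamma(t,w)=\sum_{i=1}^{r'} F_i(t)\psi'_i(w),$$
where $\psi'_1$ is $\psi_1$ plus a linear combination of the $\psi_j$ with
$j>r'$.
Thus $\psi'_1$ is a nonzero algebraic function of complexity $O(1)$, and its set
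of zeros $\Omega$ has size $O(1)$.

Because $F_1,\dots,F_{r'}$ are linearly independent, some generalized Wronskian
$W=\det(\del^{k_i}F_j)$ with all $|k_i|<r'$ is nonzero.
Suppose that $w_\nu \notin \Omega$.
Replacing $F_1$ by $P(t)\Gamma(t,w_\nu)$ multiplies $W$ by the nonzero constant
$\psi'_1(w_\nu)$.
Therefore~(\ref{highorder}) shows that $W$ vanishes at $t_\nu$ to order at least
$\eta A-r \ge \eta A/2$.

Now $W$ is a sum of $O(1)$ terms, each a polynomial of degree at most $rA$ times
an algebraic function of complexity $O(1)$.
These algebraic functions generate an extension of $\C(t)$ of degree $O(1)$.
After multiplication by a suitable nonzero $Q \in \C[t]$ of degree $O(1)$, they
become integral over $\C[t]$, and all their conjugates grow at most like
$|t|^{O(1)}$.
Hence the norm $R_0$ of $QW$ is a nonzero polynomial of degree $O(A)$.
The quotient $R_0/(QW)$ is integral over $\C[t]$, so it is holomorphic on the
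polydisc.
Thus $R_0$ also vanishes to order at least $\eta A/2$ at each $t_\nu$ with
$w_\nu \notin \Omega$.
By (R3), these points lie on a hypersurface of degree $O(1)$.
This is (b).
\end{proof}

\section{Squarefree parts}
\label{partssection}

Let $f$ be as in Theorem~\ref{parts}.
If $f$ has leading coefficient $f_0$, then $f^*(x):=f_0^{d-1}f(x/f_0)$ is monic
and $N_f(D) \le N_{f^*}(|f_0|D)$.
So we assume that $f$ is monic.
With Theorem~\ref{twists} in mind, we work with the binary form
$F(x,v):=v^df(x/v)$.

Let $K:=\Q[x]/(f)$, a product of number fields.
Let $\theta \in K$ be the image of $x$, and let $\OO$ be the maximal order of
$K$.
Let $L \subset \C$ be the splitting field of $f$, and denote the $d$
homomorphisms $K \to L$ by $\alpha \mapsto \alpha_i$.
A {\em shape} is a tuple $(T_1,\dots,T_d)$ of powers of $2$, each at least $1$,
in which $T_i$ depends only on the factor of $K$ through which the
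$i^{\operatorname{th}}$ homomorphism passes.
Given a shape, put
$$T:=\max_i T_i, \qquad \Pi:=T_1\cdots T_d.$$

\begin{lemma}
\label{factor}
There is a positive integer $c$, depending only on $f$, with the following
property.
For all relatively prime integers $x,v$ with $F(x,v) \ne 0$, there are
$\alpha,\beta \in \OO$ and a shape such that
$$c^2(x-v\theta)=\alpha\beta^2,$$
every conjugate of $\alpha_i$ has absolute value $\asymp T_i$, and
$\Pi \asymp |\sqf F(x,v)|$.
\end{lemma}

\begin{proof}
Write $(x-v\theta)={\mathfrak a}{\mathfrak b}^2$ with ${\mathfrak a}$
squarefree.
If $p \nmid \disc f$, then at most one prime of $\OO$ above $p$ divides
$x-v\theta$, and that prime has degree $1$.
Hence the norm of ${\mathfrak a}$ is $\asymp |\sqf F(x,v)|$.
Fix integral representatives of the ideal classes, and a positive integer $c$
lying in all of them.
Let ${\mathfrak c}$ represent the class of ${\mathfrak b}$, and let $\beta$
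generate $c\,{\mathfrak b}{\mathfrak c}^{-1}$.
Then $\alpha:=c^2(x-v\theta)/\beta^2$ generates ${\mathfrak a}{\mathfrak c}^2$.
By Dirichlet's unit theorem, multiplying $\beta$ by a suitable unit makes the
conjugates of $\alpha$ in each factor of $K$ comparable in size.
\end{proof}

We choose $\alpha$, $\beta$ and the shape once and for all for each pair
$(x,v)$.
Only $O(\Pi)$ elements $\alpha$ can occur with a given shape.
Taking norms shows that $\alpha$ determines $\sqf F(x,v)$.
Taking norms in a factor of $K$ with $T_i=T$ shows that $|x|+|v| \gg T$.

\begin{lemma}
\label{relation}
Fix integers $m \ge 1$ and $3 \le e \le d$, and real numbers
$0 \le \delta \le 1/2$ and $0<\kappa<1$, such that~{\rm (\ref{threshold})} holds
with $2^{e-1}(1-\delta)$ in place of $n$.
Take a shape with $T$ large, and an integer $v$ with $0<|v| \le T^\delta$.
Let $\ell_1,\dots,\ell_e \in \OO_L[t_1,\dots,t_m]$ be such that each $\ell_i$
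either is constant, or is one of the variables plus a constant, the latter being
allowed only if $T_i=T$.

Let $\Sigma$ be a set of integers $x$ for which $(x,v)$ has the given shape.
Suppose that for each $x \in \Sigma$ we have a point $t_x \in \OO_L^m$ with
$\ell_i(t_x)=\alpha_i$ for $1 \le i \le e$, and that
$$\|t_x\| \ll T, \qquad \|t_x-t_{x'}\| \ll T^{1-\kappa} \qquad
(x,x' \in \Sigma).$$
Then $\Sigma$ is a union of $O(\log T)$ sets, each of which, after $O(1)$
elements are removed, has one of the following properties:
\begin{itemize}
\item[(a)] some small nonzero $G \in \Z[t,x]$ vanishes at all the points
$(t_x,x)$;
\item[(b)] some nonzero $R \in \C[t]$ of degree $O(1)$ vanishes at all the
points $t_x$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $n<2^{e-1}(1-\delta)$ satisfying~(\ref{threshold}).
For a large integer $B$, consider the vectors $\jj \in \Z_{\ge 0}^e$ with
$|\jj|=B$ and with $j_i \le 1$ for $i \ge 3$.
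Their number $r$ is at least $2^{e-2}(B-e+3)$.
Thus we may fix $B$, and a small $\rho>0$, such that $r$ is large enough for
Lemma~\ref{mainlemma} and
\begin{equation}
\label{choiceofB}
\frac{B(1+\rho)}{2(1-\delta)} \le \frac rn.
\end{equation}
The $r$ functions $\prod_i (x-\theta_i)^{j_i/2}$ of $x$ are linearly
independent.
Indeed, distinct classes of $\jj$ modulo $2$ give square roots that are
independent over $\C(x)$.
Within one class, the functions are a common factor times the monomials of a
fixed degree in $x-\theta_1$ and $x-\theta_2$.

For $x \in \Sigma$, put $\tau_x:=\log|x/v|$.
Since $|x| \gg T$, we have $\tau_x \ge (1-\delta)\log|x|-O(1)$, and in
particular $\tau_x \ge \frac13\log T$.
By (R1), $\tau_x \le T^{O(1)}$.
So we may split $\Sigma$ into $O(\log T)$ sets on which
$\tau \le \tau_x<(1+\rho)\tau$, with $\tau \ge \frac13\log T$.
Work with one such set, and define $\phi_x(s)$ by
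$$\phi_{x,\jj}(s):=\prod_{i=1}^e \beta_i^{j_i}
\left( \frac{\ell_i(t_x+s)}{\alpha_i} \right)^{-j_i/2},$$
using the binomial series.
Condition (C1) holds with $q_x=4\alpha_1\cdots\alpha_e$.

For each $\sigma$, let $t^\sigma$ be one of the points $\sigma t_x$.
If $C$ is large, then $|(\sigma\ell_i)(t)| \asymp T_i$ throughout the polydisc
of (C2).
Hence the functions
$$\xi_i(t,w):=(\sigma\ell_i)(t)^{-1/2}(1-\sigma\theta_i \, w)^{1/2}$$
have bounded holomorphic branches there.
Lemma~\ref{factor} gives
$\sigma\beta_i=\pm c\sqrt x \, \xi_i(\sigma t_x,v/x)$.
After splitting our set into $O(1)$ parts, we may assume that the signs do not
depend on $x$, and absorb them into the $\xi_i$.
Then (C2) holds with
$$\Gamma_\jj:=\prod_i \xi_i^{j_i}, \qquad \lambda_x:=(c\sqrt x)^B, \qquad
w_x:=v/x,$$
and with constant $\mu_\jj$; the bound for $\lambda_x$ follows
from~(\ref{choiceofB}).
Condition (C3) holds with $\Lambda$ diagonal and
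$\psi_\jj(w)=\prod_i (1-\theta_iw)^{j_i/2}$.

Apply Lemma~\ref{mainlemma}.
Since $w_x$ determines $x$, its alternative (b) gives our alternative (b).
Its alternative (a) gives a relation
$\sum_\jj P_\jj(t)\prod_i\beta_i^{j_i}=0$.
Multiply together the $2^e$ expressions obtained by changing the signs of the
$\beta_i$.
In the product, substitute $\beta_i^2=c^2(x-v\theta_i)/\ell_i(t)$, and clear
denominators.
By the linear independence above, the resulting polynomial in $t$ and $x$ is
nonzero.
Its norm from $L$ to $\Q$ is the required $G$.
\end{proof}

\begin{lemma}
\label{countalpha}
Fix $0 \le \delta<7/16$, and let $\kappa_0:=9/(16(1-\delta))$.
Take a shape, and an integer $v$ with $0<|v| \le T^\delta$.
Then the number of $\alpha$ arising from pairs $(x,v)$ of that shape is
$$O\left( \Pi \, T^{-(1-\kappa_0)/2+\epsilon}+\Pi^{2/3} \right).$$
\end{lemma}

\begin{proof}
We may assume that $T$ is large.
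If $f$ is irreducible, discard the $\alpha$ that lie in a plane $\Q+\Q\theta'$,
where $\theta'$ is a root of $f$ in $K$.
There are $O(T^2)=O(\Pi^{2/3})$ of them.
For each remaining $\alpha$, choose one $x$.

Let $\iota \in \OO$ be the identity element of a factor of $K$ with $T_i=T$.
The elements $\alpha$ lie on $O(\Pi/T)$ lines $\alpha^0+\Z\iota$, where each
$\alpha^0$ is one of them.
On such a line, $\alpha=\alpha^0+t\iota$ with $t=O(T)$.
Fix $\kappa$ slightly larger than $\kappa_0$, and cut the range of $t$ into
$O(T^\kappa)$ intervals of length $U:=T^{1-\kappa}$.
It suffices to show that each interval contributes $O(U^{1/2}T^\epsilon)$.

Apply Lemma~\ref{relation} with $m=1$, $e=3$ and
$\ell_i(t)=\alpha^0_i+t\iota_i$.
Its alternative (b) leaves $O(1)$ values of $t$.
In alternative (a), we may replace $G$ by an irreducible factor.
If $G$ does not involve $x$, there are again $O(1)$ values of $t$.
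If its degree in $x$ is at least $2$, use Lemma~\ref{hilbert}(1).
So suppose that $G=Q(t)x-P(t)$.
At our points, $|Q(t)|=\gcd(P(t),Q(t))$.
If $Q$ is nonconstant, Lemma~\ref{hilbert}(2) therefore leaves $O(T^\epsilon)$
values of $t$.

It remains to treat the case $x=p(t)$, where $p \in \Q[t]$ has degree $k$.
If $k=0$, there is only one $x$, and hence only one $\alpha$.
Assume $k \ge 1$.
The polynomial $N(t):=\Nm_{K/\Q}(\alpha^0+t\iota)$ has degree at most $d$, with
equality only if $f$ is irreducible.
By Lemma~\ref{factor}, the polynomial $g(t):=N(t)F(p(t),v)$ takes a square value
at each of our points.
If $g$ is not a square in $\Q[t]$, apply Lemma~\ref{hilbert}(1) to $z^2-g(t)$,
after clearing denominators.

Suppose finally that $g$ is a square.
A root of $F(p(t),v)$ of multiplicity $\mu \ge 2$ is a root of $p'$ of
multiplicity $\mu-1 \ge \mu/2$.
So $F(p(t),v)$ has at least $dk-2(k-1)$ simple roots, and each must be a root of
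$N$.
Since $d \ge 3$, this forces $k=1$ and $\deg N=d$.
Thus $f$ is irreducible, and $N(t)$ is a constant multiple of $F(p(t),v)$.
Since $N(-\alpha^0)=0$, the element $\theta':=p(-\alpha^0)/v$ of $K$ is a root
of $f$.
Then $\alpha^0 \in \Q+\Q\theta'$, which was excluded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{parts}]
Apply Lemma~\ref{countalpha} with $v=1$ and $\delta=0$.
Since $T \ge \Pi^{1/d}$, each shape contributes
$O(\Pi^{1-7/(32d)+\epsilon})$.
There are $O((\log D)^d)$ shapes with $\Pi \ll D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{largedegree}]
For $d \le 16$ the bound is trivial, so assume $d \ge 17$.
Put
$$m:=\lceil \sqrt d \, \rceil \ge 5, \qquad
\kappa:=\tfrac12\,(2\exp(1))^{1/m}<1.$$
Then $\kappa^m2^{m-1}=\exp(1)$, which exceeds the right side
of~(\ref{threshold}).

Take $v=1$ and a shape with $T$ large.
Now every $T_i$ equals $T$, and $T^d \ll D$.
Choose one $x$ for each $\alpha$.
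In coordinates for a basis of $\OO$, cover the $\alpha$ by $O(T^{d\kappa})$
cubes of side $U:=T^{1-\kappa}$.
Fix a cube.
For each set $I \subseteq \{1,\dots,d\}$ of size $m$, apply Lemma~\ref{relation}
with $e=m$, $\delta=0$, $t_x=(\alpha_i)_{i \in I}$, and with the $\ell_i$ equal
to the coordinates.
Intersecting the resulting partitions gives $(\log T)^{O(1)}$ sets.
On each of them, apart from $O(1)$ exceptions, we have for every $I$ a nonzero
polynomial relation of degree $O(1)$ between $x$ and $(\alpha_i)_{i \in I}$.

These relations define a closed subset of $\C^{d+1}$ with $O(1)$ irreducible
components, each of degree $O(1)$.
A component on which $x$ is constant contains at most one of our points.
On any other component, extend $x$ to a transcendence basis by adjoining some of
the $\alpha_i$.
At most $m-1$ can be adjoined, so the component has dimension at most $m$.
Its projection to the $\alpha$ coordinates then contains $O(U^m)$ lattice points
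of the cube.

Summing over cubes and shapes, we obtain
$N_f(D) \ll D^{\kappa+(1-\kappa)m/d+\epsilon}$.
By convexity of the exponential function and $m \ge 5$, we have
$\kappa \le 1/2+1.01/m$.
Also $(1-\kappa)m/d \le m/(2d) \le 0.63/\sqrt d$.
The sum of these bounds is less than $1/2+2/\sqrt d$.
\end{proof}

\section{Twists of elliptic curves}
\label{twistsection}

We keep the notation of Section~\ref{partssection}, with $f$ equal to the cubic
of Theorem~\ref{twists}.
Lemma~\ref{countalpha} will handle small $v$.
For large $v$, we fix $\alpha$ instead.

\begin{lemma}
\label{conic}
Let $1 \le V \le X$ with $X$ large, and let $\alpha$ have a shape with
$\Pi \ll X$.
Then $\alpha$ arises from $O(V^{1/2}\log X)$ pairs $(x,v)$ with $0<|v| \le V$.
\end{lemma}

\begin{proof}
Fix square roots of the $\alpha_i$.
Given a pair, put $\xi_i:=\sqrt{\alpha_i}\,\beta_i$ and $Y:=\max(|x|,|v|)$.
Since $\xi_i^2=c^2(x-v\theta_i)$, we have $|\xi| \asymp Y^{1/2}$, and $\xi$
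defines a point of the fixed smooth conic
$$\calC: \quad (\theta_2-\theta_3)\xi_1^2+(\theta_3-\theta_1)\xi_2^2
+(\theta_1-\theta_2)\xi_3^2=0$$
in $\PP^2(\C)$.
The map $\calC \to \PP^1$ sending $\xi$ to $(x:v)$ is unramified over $v=0$.
The preimage of $\PP^1(\R)$ is a finite union of arcs of finite length in the
Fubini--Study metric.
The part of it where $|v|/Y \le \omega$ consists of $O(1)$ arcs of length
$O(\omega)$, so it can be covered by $O(1+\omega/\varrho)$ discs of radius
$\varrho$, for any $\varrho>0$.

Suppose that three pairs with distinct ratios $(x:v)$ give points in one disc.
Three points of a smooth conic are not collinear, so the determinant of the
three vectors $\xi$ is nonzero.
Its square is $\Nm_{K/\Q}(\alpha)$ times the discriminant of three elements of
$\OO$, so its absolute value is at least $1$.
On the other hand, Taylor expansion along $\calC$ bounds it by
$O((Y_1Y_2Y_3)^{1/2}\varrho^3)$.
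Hence
\begin{equation}
\label{threepoints}
(Y_1Y_2Y_3)^{1/2}\varrho^3 \gg 1.
\end{equation}

For the range $Y_0 \le Y<2Y_0$, take $\omega=\min(1,V/Y_0)$, and take $\varrho$
to be a small constant times $Y_0^{-1/2}$.
By~(\ref{threepoints}), this range contains
$O(1+\omega Y_0^{1/2})=O(V^{1/2})$ pairs.
We use $O(\log X)$ such ranges to cover $Y \le X^4$.
For the range $Y_0 \le Y<Y_0^{4/3}$ with $Y_0 \ge X^4$, take
$\omega=\varrho=Y_0^{-3/4}$.
The left side of~(\ref{threepoints}) is then at most $Y_0^{-1/4}$, so this range
contains $O(1)$ pairs.
By (R1), $\log Y \le X^{O(1)}$, so $O(\log X)$ ranges of this second kind
suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{twists}]
Suppose that $y_0^2=F(x_0,D) \ne 0$.
As in~\cite{browningchan}, write $x_0=ax$ and $D=av$ with $a:=\gcd(x_0,D)$.
Then $y_0^2=a^3F(x,v)$, so $a=\sqf F(x,v)$.
Thus $\alpha$ and $v$ determine $D$.
At the cost of a factor $X^\epsilon$, we may fix the shape and assume that
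$V/2<|v| \le V$, where $1 \le V \le X$.
Then $\Pi \ll X/V$.

If $V \ge X^{1/15}$, Lemma~\ref{conic} bounds the number of pairs $(\alpha,v)$
by $O(\Pi V^{1/2}\log X)$, which is $O(X^{29/30}\log X)$.
If $V<X^{1/15}$ and $\Pi \le X^{9/10}$, the number of pairs is
$O(\Pi V)=O(X^{29/30})$.
In the remaining case, $T \ge X^{3/10}$ and $|v| \le T^{2/9}$.
Lemma~\ref{countalpha} with $\delta=2/9$ then gives the bound
$$O\left( V\Pi \, T^{-31/224+\epsilon}+V\Pi^{2/3} \right)=O(X^{29/30}).
\qedhere$$
\end{proof}

\section{Discriminants}
\label{discriminantsection}

This section contains the proof of Theorem~\ref{discriminants}.
We begin by discarding some pairs $(a,b)$.

There are $O(X^{1/2})$ pairs with $ab=0$.
Suppose that $x^3+ax+b$ has an integer root $x_0$, and put $k:=3x_0^2+a$.
Then $x_0$ and $k$ determine the pair, and the discriminant is
$k^2(9x_0^2-4k)$.
For each $k$ with $0<|k| \le X^{1/2}$, there are $O(X^{1/2}/|k|)$ possible
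$x_0$.
This accounts for $O(X^{1/2}\log X)$ pairs.
Next consider the pairs with $|a| \ll X^{1/2}$.
The number of $b$ for a given $a$ is $O(X^{1/2})$ if $|a| \le X^{1/3}$, and
$O(1+X|a|^{-3/2})$ otherwise.
So there are $O(X^{5/6})$ such pairs.

Call $(a,b)$ {\em primitive} if no prime $p$ has $p^2 \mid a$ and $p^3 \mid b$.
Every pair is $(k^2a',k^3b')$ with $(a',b')$ primitive, and passing to $(a',b')$
divides the discriminant by $k^6$.
Hence it suffices to count the primitive pairs with
\begin{equation}
\label{remaining}
X/2<|4a^3+27b^2| \le X, \qquad ab \ne 0, \qquad
\text{$x^3+ax+b$ irreducible}, \qquad |a|>C_0X^{1/2},
\end{equation}
where $X$ is large and $C_0$ is a large constant.

Following Mordell~\cite{mordell1969}, attach to $(a,b)$ the form
$u^3+auv^2+bv^3$, together with the vector $(1,0)$ at which it takes the value
$1$.
The $\SL_2(\Z)$-class of the form and the vector determines $(a,b)$.
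We now reduce the form.

\begin{lemma}
\label{reduction}
There is a compact set ${\mathcal K}$ of real binary cubic forms of nonzero
discriminant with the following property.
For each pair satisfying~{\rm (\ref{remaining})}, the form and the vector above
are $\SL_2(\Z)$-equivalent to a form
$$F=f_0u^3+f_1u^2v+f_2uv^2+f_3v^3$$
and a vector $(u,v)$ with $v \ne 0$, such that the form
$$\widetilde F(\tilde u,\tilde v):=X^{-1/4}F(y\tilde u,\tilde v/y)$$
lies in ${\mathcal K}$ for some power $y$ of $2$ with $1 \le y \ll X^{1/12}$.
\end{lemma}

\begin{proof}
Our form is $|4a^3+27b^2|^{1/4}$ times one of two fixed real forms, composed
with a real matrix of determinant $\pm 1$.
The columns of that matrix generate a lattice.
A reduced basis of this lattice has lengths $\asymp 1/y$ and $\asymp y$, for
some power $y \ge 1$ of $2$.
Using this basis gives $\widetilde F \in {\mathcal K}$.
In particular, $f_i \ll X^{1/4}y^{2i-3}$.
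Since $F$ is irreducible, $f_0 \ne 0$, so $y \ll X^{1/12}$.
The Hessian
$${\mathcal H}_F(u,v)=(f_1^2-3f_0f_2)u^2+(f_1f_2-9f_0f_3)uv+(f_2^2-3f_1f_3)v^2$$
is a covariant, so its value at our vector is $-3a$.
If $v=0$, then $u=\pm1$ and $a \ll X^{1/2}$, contrary to~(\ref{remaining}).
\end{proof}

Fix $y$, $f_0$, $f_1$ and $f_2$.
Regard $t:=f_3$ as a parameter, and write $F_t$ and $\widetilde F_t$ for the two
forms.
Put $T:=X^{1/4}y^3$, so that
$$t \ll T, \qquad X^{1/4} \le T \ll X^{1/2}, \qquad
\widetilde F_t=\widetilde F_0+(t/T)\tilde v^3.$$

\begin{lemma}
\label{interval}
Fix $\kappa$ with $3/4<\kappa<1$.
The number of primitive pairs satisfying~{\rm (\ref{remaining})} that give the
chosen $y,f_0,f_1,f_2$, and for which $t$ lies in a given interval of length
$U:=T^{1-\kappa}$, is $O(U^{1/2}T^\epsilon)$.
\end{lemma}

\begin{proof}
Index these pairs by $\nu$, so that $F_{t_\nu}(u_\nu,v_\nu)=1$.
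By (R2), each value of $t$ occurs for $O(1)$ indices.
Let $t^0$ be one of the $t_\nu$.
We will construct clusters with $L=\Q$ and $m=1$.

Let $F_*(\xi_1,\xi_2):=\xi_1\xi_2(\xi_1+\xi_2)$.
The map $g \mapsto F_* \circ g^{-1}$ is an unramified covering of degree $18$
from $\GL_2(\C)$ to the space of complex cubic forms of nonzero discriminant.
If $C$ is large, then $\widetilde F_t$ stays in a fixed compact subset of that
space on the complex disc $|t-t^0| \le T/C$.
So there are $18$ holomorphic matrices $g(t)$ on the disc with
$\widetilde F_t \circ g(t)=F_*$.
They and their inverses are bounded, and their entries are algebraic of bounded
complexity.

Let $E$ be the diagonal matrix with entries $y$ and $1/y$.
Define a column vector $\xi$ by $(u_\nu,v_\nu)^{\mathsf T}=Eg(t_\nu)\xi$, and
put $N_\nu:=\max(|u_\nu|/y,|v_\nu|y) \ge 1$.
Then $F_*(\xi)=X^{-1/4}$ and $|\xi| \asymp N_\nu$.
Changing the branch of $g$ permutes the three linear factors of $F_*$
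arbitrarily, up to roots of unity.
After splitting the indices into $18$ sets, we may therefore assume that, for
one fixed branch, $\xi_1$ is always the smallest of the three factors.
The other two then have size $\asymp N_\nu$.
Thus $w_\nu:=\xi_1/\xi_2$ satisfies
$$|w_\nu| \ll e^{-\tau_\nu}, \qquad \text{where }
\tau_\nu:=\log(X^{1/4}N_\nu^3) \ge \tfrac13\log T.$$
Choose $n<3$ with $\kappa n>9/4$.
By (R2), $\tau_\nu \le T^{O(1)}$, so after a further splitting into $O(\log T)$
sets we may assume that $\tau \le \tau_\nu \le 3\tau/n$, with
$\tau \ge \frac13\log T$.

Put $\gamma_\nu(s):=Eg(t_\nu+s)g(t_\nu)^{-1}E^{-1}$.
This matrix satisfies
\begin{equation}
\label{transport}
F_{t_\nu+s} \circ \gamma_\nu(s)=F_{t_\nu}, \qquad \gamma_\nu(0)=1.
\end{equation}
Comparing coefficients in~(\ref{transport}) gives four polynomial equations over
$\Z$ in $s$ and the four entries of $\gamma_\nu$.
Their Jacobian determinant $J$ at the identity matrix and $s=0$ is an integer of
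size $O(T^4)$.
It is nonzero because the covering above is unramified.
Substitute $s=J^2s'$ and $\gamma_\nu=1+J\gamma'$, and multiply by the adjugate
of the Jacobian matrix.
After division by $J^2$, the equations express $\gamma'$ as a polynomial over
$\Z$ in $s'$ and $\gamma'$, in which each term is divisible by $s'$ or has
degree at least $2$.
Solving recursively shows that $\gamma_\nu(J^2s)$ has coefficients in $\Z$.

Fix a large integer $B$, and let $r:=B+1$.
Define
$$\binom{u_\nu(s)}{v_\nu(s)}:=\gamma_\nu(s)\binom{u_\nu}{v_\nu}
=\xi_2 \, Eg(t_\nu+s)\binom{w_\nu}{1},$$
and let $\phi_\nu(s)$ have the entries $u_\nu(s)^jv_\nu(s)^{B-j}$ for
$0 \le j \le B$.
Condition (C1) holds with $q_\nu=J^2$.
Let $\Gamma(t,w)$ consist of the same monomials in the two coordinates of
$Eg(t)(w,1)^{\mathsf T}$, and let $\lambda_\nu:=\xi_2^B$.
We may take $\mu_j$ to be a constant times $y^{2j-B}$.
The powers of $y$ cancel in the product of the $\mu_j$, and
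$|\lambda_\nu| \ll N_\nu^B \le e^{r\tau/n}$.
So (C2) holds, after enlarging $C$.
Condition (C3) holds with $\Lambda(t)$ the $B^{\operatorname{th}}$ symmetric
power of $Eg(t)$, and with $\psi_j(w)=w^j$.
Apply Lemma~\ref{mainlemma}.

\medskip
\noindent{\em Case 1.} Alternative (b) holds.

The equation $R(t_\nu)=0$ allows $O(1)$ indices.
It remains to show that $w_\nu$ determines $(a,b)$ up to $O(1)$ choices.
The quantity
$${\mathcal H}_F(u,v)^3/(\disc(F)F(u,v)^2)$$
is unchanged by linear changes of variable, and by scaling either the form or
the vector.
It equals $27a^3/(4a^3+27b^2)$, and it can also be computed from $F_*$ and
$(w_\nu,1)$.
Hence $w_\nu$ determines $a^3/b^2$.
Two pairs with $ab \ne 0$ and the same $a^3/b^2$ are related by
$(a',b')=(k^2a,k^3b)$ with $k \in \Q^*$.
If both are primitive, then $k=\pm1$.

\medskip
\noindent{\em Case 2.} Alternative (a) holds.

Then a small nonzero polynomial $G(t,z)$ vanishes at every point
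$(t_\nu,u_\nu/v_\nu)$, and we may replace it by an irreducible factor.
If $G$ does not involve $z$, there are $O(1)$ values of $t$.
If its degree in $z$ is at least $2$, use Lemma~\ref{hilbert}(1).

Suppose that $G=Q(t)z-P(t)$.
Since $u_\nu$ and $v_\nu$ are relatively prime,
$(P(t_\nu),Q(t_\nu))=k_\nu(u_\nu,v_\nu)$ for some integer $k_\nu$.
By Lemma~\ref{hilbert}(2), $k_\nu$ takes $O(T^\epsilon)$ values.
The polynomial $R_1(t):=F_t(P(t),Q(t))$ satisfies $R_1(t_\nu)=k_\nu^3$, so we
are done if $R_1$ is nonconstant.
If it were constant, the right side of the identity
$$F_0(P/Q,1)=-t+R_1/Q^3$$
would have a simple pole at $t=\infty$.
But $F_0(z,1)$ is a polynomial of degree $3$, since $f_0 \ne 0$, so every pole
of the left side has order divisible by $3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{discriminants}]
For a given $y$, there are $O(X^{3/4}y^{-3})$ triples $(f_0,f_1,f_2)$.
For each triple, the range of $t$ is covered by $O(T^\kappa)$ intervals of
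length $T^{1-\kappa}$.
Take $\kappa$ close to $3/4$.
By Lemma~\ref{interval}, the number of primitive pairs
satisfying~(\ref{remaining}) with this $y$ is
$$O\left( X^{3/4}y^{-3}\,T^{7/8+\epsilon} \right)
=O\left( X^{31/32+\epsilon}y^{-3/8} \right).$$
Summing over the powers $y$ of $2$ completes the proof.
\end{proof}

\begin{rem}
The bounds for the size of solutions in (R1) and (R2) are used only to limit the
number of ranges in which the height of a solution can lie.
Inside each range, the estimates do not deteriorate as the height grows.
The argument gives no new bound for the solutions of an individual equation.
\end{rem}

\end{document}
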